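\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cE}{\mathcal E}
\newcommand{\sA}{\mathsf A}
\newcommand{\sG}{\mathsf G}
\newcommand{\sK}{\mathsf K}
\newcommand{\sP}{\mathsf P}
\newcommand{\uP}{\underline{\mathsf P}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\title{Exponential mixing and the finitary Bernoulli property}
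\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a $C^{1+\alpha}$ diffeomorphism preserving a smooth measure. Suppose that $f$ has a uniformly expanded bundle whose invariant complement grows at most like $\exp(n^\gamma)$ with $\gamma<1/2$. We prove that if $f$ is exponentially mixing, then it is finitarily Bernoulli: off invariant null sets, a homeomorphism conjugates it to a Bernoulli shift. In particular, entropy classifies the time-one maps of geodesic flows in variable negative curvature up to such a conjugacy.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Let $M$ be a closed manifold, $f$ a $C^{1+\alpha}$ diffeomorphism of $M$, and $\mu$ an invariant probability measure with a smooth positive density. The map is \emph{exponentially mixing} if there are $\mathbf r,C,\eta>0$ such that
\begin{equation}\label{eq:EM}
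|\mu(\phi\cdot\psi\circ f^n)-\mu(\phi)\mu(\psi)|\le Ce^{-\eta n}\|\phi\|_{C^{\mathbf r}}\|\psi\|_{C^{\mathbf r}}\qquad(n\ge0).
\end{equation}
By mollification, the same then holds with other constants for H\"older observables of any exponent.

Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKRH} proved that such a map is isomorphic to a Bernoulli shift. Their isomorphism comes from Ornstein theory and is only measurable. No measurement of the initial point, however precise, need reveal even one of the independent symbols. We study when the symbols can be read from the point, and the point from the symbols.

\begin{definition}
Two measure preserving homeomorphisms of compact metric spaces are \emph{finitarily isomorphic} if they have invariant Borel sets of full measure on which they are conjugate by a measure preserving homeomorphism.
\end{definition}

For shifts this is the usual notion of a finitary code with finitary inverse; see \cite{DK}. We say that $f$ has a \emph{slow center} if there are a continuous invariant splitting $TM=E^u\oplus E^{cs}$ with $E^u\ne0$ and constants $C$, $\lambda>1$, $0<\gamma<1/2$ such that
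\begin{equation}\label{eq:slow}
\|Df^{-n}|E^u\|\le C\lambda^{-n},\qquad \|Df^n|E^{cs}\|\le C\exp(n^\gamma)\qquad(n\ge0).
\end{equation}
Zero Lyapunov exponents are allowed, and $E^{cs}$ need not be integrable.

\begin{theorem}\label{thm:main}
If $f$ is exponentially mixing and has a slow center, then $(f,\mu)$ is finitarily isomorphic to every finite alphabet Bernoulli shift of entropy $h_\mu(f)$.
\end{theorem}

\begin{corollary}\label{cor:open}
Under these assumptions, let $(p_1,\dots,p_l)$ be a positive probability vector of entropy $h_\mu(f)$. Then there are disjoint \emph{open} sets $U_1,\dots,U_l\subset M$ with $\mu(U_i)=p_i$ that form an independent generator for $f$.
\end{corollary}

\begin{corollary}\label{cor:geo}
The time-one map of the geodesic flow of a closed connected negatively curved manifold, with Liouville measure, is finitarily isomorphic to a Bernoulli shift. Two such maps are finitarily isomorphic if and only if they have the same entropy.
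\end{corollary}

\subsection{Broader context}
The Bernoulli property was proved for ergodic toral automorphisms by Katznelson \cite{Katz}, for geodesic flows by Ornstein and Weiss \cite{OW}, and for Anosov flows by Ratner \cite{Rat}. The theorem of \cite{DKRH} derives it from the rate of mixing alone. It has been extended to SRB measures \cite{Mal}, and related criteria for skew products appear in \cite{DQ,Dou}. All these results concern measurable isomorphism.

The finitary theory began with Keane and Smorodinsky, who classified Bernoulli shifts and mixing finite Markov chains by entropy \cite{KS1,KS2}. It was extended to countable chains with exponential return times by Rudolph \cite{Rud2}, who also gave an abstract characterization \cite{Rud1}, and to finitely dependent processes by Smorodinsky \cite{Smo}. It is not a formal strengthening of Ornstein theory. Gabor \cite{Gab} showed that the finitary versions of Sinai's theorem and of the theorem on factors of Bernoulli shifts are false.

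The classical positive results rely on times at which the process starts afresh. A center direction rules these out, since an unstable leaf never forgets its position in that direction. Lind \cite{Lind} examined this difficulty for nonhyperbolic toral automorphisms. Theorem \ref{thm:main} applies to them, but its point is that it uses no algebraic structure. For the maps of Corollary \ref{cor:geo}, the probabilities of future itineraries depend on the center position through the unstable Jacobian. We know of no earlier proof of the finitary Bernoulli property for them.

The Bernoulli property alone does not give our conclusion. In a finitarily Bernoulli system, an open set of positive measure contains the image of a cylinder modulo a null set. So it is avoided for $n$ steps with exponentially small probability. Katok's Bernoulli maps of surfaces \cite{Kat} have a fixed point with identity derivative, near which a set of measure $e^{-o(n)}$ stays for $n$ steps. Hence they are not finitarily Bernoulli.

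Unlike \cite{DKRH}, we need the uniform hypothesis \eqref{eq:slow}. The following is left open.

\begin{question}
Can $\exp(n^\gamma)$ in \eqref{eq:slow} be replaced by an arbitrary subexponential bound? Can the splitting be dispensed with?
\end{question}

\subsection{Outline of the proof}
Let $Y$ be a Bernoulli system. Suppose that a closed invariant set $Z\subset M\times Y$ carries a coupling of the two measures, and that almost all its fibers in both directions are points. Then $Z$ is the graph of a finitary isomorphism. We construct $Z$ as a decreasing intersection. The idea of shrinking the support of a coupling with a marriage lemma is due to Keane and Smorodinsky \cite{KS1}.

We first describe $\mu$ by a Markov chain on unstable plaques: apply $f$, then resample along a plaque. This resembles the Markov approximations of \cite{Ch}. Here, however, the resampled orbits are shadowed by true orbits whose law is exactly $\mu$. The transition probabilities are H\"older, and at certain times the true orbit reveals the state of the chain.

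We then couple this chain to $Y$ by rules of bounded range, called schemes, and refine them in two alternating ways. One refinement makes the orbit determine a long block of symbols. The other makes the symbols determine a long piece of orbit.

The second refinement contains the main difficulty. Once the symbols determine much of the orbit, little randomness remains to mix the center, and \eqref{eq:EM} says nothing directly about the conditioned dynamics. Proposition \ref{prop:forget} shows that, given typical symbols, the chain still forgets its initial state, uniformly in that state. By exponential mixing, the dependence on the initial state disappears when we average over any window of $m$ symbols. The Efron--Stein inequality then forces this dependence to be very sensitive to individual symbols. A connectivity property of the scheme bounds the total sensitivity by the variance of a martingale, through a comparison along paths in the spirit of \cite{DS}. The result is accuracy $e^{-cm}$ in time of order $m^2$. This is the source of the condition $\gamma<1/2$.

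\subsection{The choice of parameters}
Put $\Lambda_n=\exp(n^\gamma)$. A quantity is \emph{moderate} if it is at most $C\Lambda_n^C$ for a constant $C$ independent of $n$. Each refinement has a scale $n$, chosen after all constants of the previous scheme. The letters $C,c,\theta$ denote positive constants that may depend on that scheme and change from line to line. The constants $c_0,c_1,c_2$ do not depend on the scheme.

\subsection{Layout of the paper}
Section \ref{sec:prelim} collects elementary tools. Section \ref{sec:models} axiomatizes the Markov chain, and Section \ref{sec:geom} constructs it for $f$. Section \ref{sec:schemes} introduces schemes and reduces Theorem \ref{thm:main} to the two refinements. Section \ref{sec:forget} proves the loss of memory. The refinements are carried out in Sections \ref{sec:XY} and \ref{sec:YX}. Section \ref{sec:ex} gives examples.

\section{Preliminaries}\label{sec:prelim}
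``H\"older'' means H\"older with some positive exponent. Suppose that $u$ is bounded, H\"older and zero outside a set $A$, and that $v$ is bounded and H\"older on $A$. Then $uv$, extended by zero, is H\"older. We use this without comment.

For a function $G$ of independent variables $(y_t)$, let $\E_JG$ be its average over the variables with $t\in J$. The Efron--Stein inequality \cite{ES} states that, for finite $J$,
\begin{equation}\label{eq:ES}
\E(G-\E_JG)^2\le\sum_{t\in J}\E(G-\E_{\{t\}}G)^2.
\end{equation}

The following is the form of the marriage lemma that we need.

\begin{lemma}\label{lem:prune}
Let $\sA$ be a finite nonnegative matrix whose rows are grouped into classes. Suppose that $k$ classes and $l$ columns contain nonzero entries. There is a nonnegative matrix $\sA'$ that vanishes wherever $\sA$ does, has the same sum as $\sA$ over each class and each column, and has at most $k+l$ nonzero entries. In particular, at most $l$ classes contain more than one nonzero entry of $\sA'$.
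\end{lemma}

\begin{proof}
The nonnegative matrices with these sums and with support inside that of $\sA$ form a nonempty compact polytope defined by $k+l$ equations. Take a vertex.
\end{proof}

\section{Plaque models}\label{sec:models}

\subsection{Definition}
Let $f$ be a homeomorphism of a compact metric space $X$, with an ergodic invariant probability measure $\mu$. Consider the following data.

There is a compact metric space $S$ of \emph{states}, of finite upper box dimension, and a finite alphabet $I$. Each letter $i$ comes with a closed set $S^i\subset S$, a H\"older map $s\mapsto si$ from $S^i$ to $S$, and a H\"older function $p_i\colon S\to[0,1]$ vanishing outside $S^i$. We require $\sum_ip_i=1$.

A word $a=a_1\dots a_n$ is \emph{admissible} at $s$ if the states $s_0=s$, $s_j=s_{j-1}a_j$ are all defined. We then call $(s,a)$ a \emph{path}, write $sa=s_n$, and call $sa$ an \emph{$n$-descendant} of $s$. Admissibility of a given word is a closed condition on $s$, and the infinite paths form a compact space.

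A continuous map assigns to each infinite path its \emph{point} $x(s,a)\in X$, in such a way that
\[
f(x(s,a_1a_2\dots))=x(sa_1,a_2a_3\dots).
\]
Let $\gamma_s$ be the compact set of points of paths starting at $s$. Let $\sigma_s$ be the law of the point when the letters are drawn successively with probabilities $p_i(s_j)$. Then
\begin{equation}\label{eq:nest}
f^{-|a|}\gamma_{sa}\subset\gamma_s,\qquad \sigma_s=\sum_ip_i(s)f_*^{-1}\sigma_{si},
\end{equation}
and $\diam f^{-|a|}\gamma_{sa}\to0$ uniformly as $|a|\to\infty$. Finally, there is a probability measure $\pi$ on $S$ with $\mu=\int\sigma_s\,d\pi(s)$.

\begin{definition}
These data form a \emph{plaque model of entropy $h>0$} if the following hold.

\smallskip\noindent\textbf{(P1)} There are $C,\theta>0$ with these properties. If a word $a$ of length $n$ is admissible at $s$ and $s'$, then $d(sa,s'a)\le C\Lambda_n^Cd(s,s')^\theta$. If $a'$ is another such word and $d(s,s')\le C^{-1}\Lambda_n^{-C}$, then $sa=sa'$ if and only if $s'a=s'a'$.

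\smallskip\noindent\textbf{(P2)} For each H\"older exponent there are $C,c>0$ such that, for all $s$, $n$ and $\Psi$,
\[
|\sigma_s(\Psi\circ f^n)-\mu(\Psi)|\le Ce^{-cn}\|\Psi\|_{\text{H\"ol}}.
\]

\noindent\textbf{(P3)} For every $\eps>0$, all large $n$ and every $s$, one can declare at most $e^{(h+\eps)n}$ of the $n$-descendants of $s$ \emph{typical}, as follows. Each typical $s'$ has $\sigma_s(f^{-n}\gamma_{s'})\le e^{-(h-\eps)n}$. The union of the sets $f^{-n}\gamma_{s'}$ over the other descendants has $\sigma_s$-measure at most $\eps$.

\smallskip\noindent\textbf{(P4)} There are $c_0>0$, a letter $*$, a set $F\subset I$, a nonempty open set $S_*\subset S$, a H\"older function $\beta\colon X\to[0,1]$, and a H\"older map $q$ from $O=\{\beta>0\}$ to $S$, such that:
\begin{enumerate}
\item[(a)] if $x=x(s,a)\in O$, then $s=q(x)$ and $a_1\in F$;
\item[(b)] on $S_*$, the function $s\mapsto\sigma_s(\beta)$ is H\"older and at least $c_0$, the function $p_F=\sum_{i\in F}p_i$ is at most $1-c_0$, and $p_*=0$;
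\item[(c)] $p_*\le1-c_0$ everywhere, and $si\in S_*$ only if $i=*$;
\item[(d)] the sets $\gamma_s$, $s\in S_*$, are disjoint; on $S_*$ the measure $\pi$ has no atoms and is positive on nonempty open sets; and $\mu(\bigcup_{s\in E}\gamma_s)\le\pi(E)/c_0$ for compact $E\subset S_*$.
\end{enumerate}
\end{definition}

A point usually has many paths. Condition (a) says that on $O$ it nevertheless reveals the current state and something about the next letter. For $E\subset S_*$ put $O(E)=q^{-1}E$. By (a) and (b),
\begin{equation}\label{eq:OE}
\mu(O(E))=\int_E\sigma_s(O)\,d\pi(s)\ge c_0\pi(E).
\end{equation}

\begin{theorem}\label{thm:abstract}
Two systems that have plaque models of the same entropy are finitarily isomorphic.
\end{theorem}

\subsection{Bernoulli shifts}\label{ss:bern}
Consider a Bernoulli shift on a finite alphabet $A\supset\{0,1\}$ in which all symbols have positive probability. Let $S$ be the space of pasts $(x_j)_{j\le0}$, let $\pi$ be their law, and let $I=A\times A$. The letter $(u,v)$ is admissible at pasts ending in $u$. It appends $v$, and has the probability of $v$. The point of a path is the resulting two-sided sequence.

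Take $*=(1,0)$ and $F=\{(0,0)\}$. Let $S_*$ consist of the pasts ending in $10$, let $\beta$ be the indicator of $\{x_{-1}x_0x_1=100\}$, and let $q(x)$ be the past of $x$. Then (P3) is the law of large numbers, and the other axioms are immediate. So a Bernoulli shift of entropy $h>0$ has a plaque model of entropy $h$.

\subsection{Two recurrence lemmas}
A set of states is \emph{$n$-separated} if no path of length between $1$ and $n$ begins and ends in it.

\begin{lemma}\label{lem:sep}
Let $\Sigma\subset S_*$ be nonempty and open. For all large $n$, it contains an open $n$-separated set of $\pi$-measure at least $c_0/(32n)$.
\end{lemma}

\begin{proof}
Fix a compact $E\subset\Sigma$ with $\pi(E)>0$. For $s\in E$, let $A_n(s)$ be the set of states in $E$ that have $s$ as a $j$-descendant for some $1\le j\le n$. By \eqref{eq:nest} and (P4d), each $j$ contributes at most one state. It contributes only if $f^{-j}\gamma_s\subset\bigcup_{s'\in E}\gamma_{s'}$.

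For $\pi$-almost every $s$, the set $\gamma_s$ contains a point whose backward orbit is generic for $\mu$. For such $s$ and large $n$, (P4d) gives
\[
\#A_n(s)\le D:=2n\pi(E)/c_0.
\]
Also $s\notin A_n(s)$, since $f^{-j}\gamma_s\subset\gamma_s$ would give $\mu(\gamma_s)\ge1/j$, whereas $\mu(\gamma_s)=0$. For large $n$, both properties hold on a compact set $E'\subset E$ with $\pi(E')\ge\pi(E)/2$.

The descendant relation is closed. So we can cut $E'$ into finitely many Borel pieces, none of which contains both a state $s$ and a state of $A_n(s)$. Select the pieces independently with probability $1/(2D)$. Keep $s$ if its piece is selected and no piece meeting $A_n(s)$ is selected. Each $s$ is kept with probability at least $1/(4D)$, and the kept set is $n$-separated. For some outcome it has measure at least $\pi(E)/(8D)$. Take a compact subset with at least half of that measure, and then a small open neighborhood of it.
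\end{proof}

\begin{lemma}\label{lem:dense}
Let $\Sigma\subset S_*$ be nonempty and open. There is $\ell_0$ such that for every $n$ some nonempty open set $\Sigma'\subset\Sigma$ has the following property. Every path of length at most $n$ that ends in $\Sigma'$ is in $\Sigma$ at the times $0,\ell_0,2\ell_0,\dots$ before its end.
\end{lemma}

\begin{proof}
By \eqref{eq:OE} and (P2), there are a compact set $A\subset O(\Sigma)$ and $L$ such that $\sigma_s(f^{-L}A)>0$ for all $s$. By uniform continuity of the point, there is $\ell_0>L$ such that every state has an admissible word of length $\ell_0$ all of whose continuations satisfy $f^Lx\in O(\Sigma)$.

Concatenate such words, and let $s'$ be the state at time $n\ell_0+L$. Then $s'\in\Sigma$ by (P4a). Every $x\in\gamma_{s'}$ satisfies $f^{-j\ell_0}x\in O(\Sigma)$ for $1\le j\le n$. By (P4a) again, every path of length at most $n$ ending at $s'$ has the required visits. The end states of the paths that miss one of these visits form a compact set. Take a neighborhood of $s'$ in $\Sigma$ that avoids this set.
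\end{proof}

\section{Exponential mixing gives a plaque model}\label{sec:geom}

\begin{proposition}\label{prop:model}
Under the assumptions of Theorem \ref{thm:main}, the system $(M,f,\mu)$ has a plaque model of entropy $h_\mu(f)$.
\end{proposition}

\subsection{Unstable leaves}
We use standard facts about a dominated, uniformly expanded bundle \cite{HPS,PS,BDV}. Choose the metric so that $\|Df^{-1}|E^u\|\le\lambda^{-1}$, decreasing $\lambda>1$ if necessary. The bundle $E^u$ is H\"older and tangent to an invariant foliation. Write $d^u$ for the distance along leaves.

Every point is the center of a chart of a fixed size $\eps_0$ in which the leaves are graphs of small slope. We call these graphs \emph{local leaves}. Let $u$ be the unstable coordinate of a point, and let $s$ be the intersection of its local leaf with $\{u=0\}$. Then $(u,s)$ are bi-H\"older coordinates.

Let $J_n$ be the Jacobian of $f^n$ along $E^u$. Each leaf carries a measure $\fm$, defined up to a constant factor, whose density with respect to leaf volume is
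\[
x\mapsto\prod_{j\ge1}J_1(f^{-j}x_0)/J_1(f^{-j}x).
\]
The map $f$ carries these measures to one another. The conditional measures of $\mu$ on local leaves are proportional to $\fm$, with densities that are H\"older in $(u,s)$. By Pesin's formula, $h:=\mu(\log J_1)=h_\mu(f)$.

The next lemma is a uniform version of the finite time holonomy used in \cite{BW,DKRH}.

\begin{lemma}\label{lem:hol}
Let $D,D'$ be local leaves of one chart at $C^0$ distance $r\le1/(C\Lambda_n)$. There is a $C^1$ embedding $H$ of the central half of $D$ into $D'$ such that
\[
d(x,Hx)\le Cr,\qquad \max_{0\le j\le n}d(f^jx,f^jHx)\le C\Lambda_nr,\qquad |\log\operatorname{Jac}H|\le Cn(\Lambda_nr)^\theta.
\]
\end{lemma}

\begin{proof}
Fix a smooth distribution close to $E^{cs}$. Let $\mathcal V_z$ be the exponential image of a small ball of fixed radius in its plane at $z$. A vector $v=v^u+v^{cs}$ tangent to $f^{-n}\mathcal V_z$ satisfies $|Df^nv^u|\le\eps|Df^nv^{cs}|$ with $\eps$ small. By \eqref{eq:slow},
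\[
|v^u|\le C\eps|v^{cs}|,\qquad |Df^jv|\le C\Lambda_n|v|\quad(0\le j\le n).
\]
So $f^{-n}\mathcal V_{f^nx}$ contains a disc about $x$ of radius $c/\Lambda_n$ that is uniformly transverse to $E^u$. Let $Hx$ be its intersection with $D'$. The distance estimates follow.

The map $f^nHf^{-n}$ is projection along the discs $\mathcal V_z$ between leaves at distance $O(\Lambda_nr)$. It is locally a $C^1$ diffeomorphism on a uniform scale, with Jacobian $1+O((\Lambda_nr)^\theta)$, because $E^u$ is H\"older. Multiplying by $J_n(x)/J_n(Hx)$ gives the last estimate. If $Hx=Hx'$, then the orbits of $x$ and $x'$ stay close along their leaves up to time $n$. Local injectivity at time $n$ then gives $x=x'$.
\end{proof}

\subsection{The chain}
A \emph{box} is a set $B=\{|u|\le R_1,\ |s|\le R_2\}$ in the above coordinates. Its \emph{plaques} $D_s$ are the sets with $s$ fixed. We write $tB$ for the box with both radii multiplied by $t$.

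Fix a nonperiodic point $z$. We cover $M$ by the interiors of the following boxes:
\begin{itemize}
\item a box $B_*$ centered at $z$, with $R_1=R$;
\item a box $B_\circ$ centered at $f^{-1}z$, with $R_1=R_2=KR$;
\item finitely many \emph{small} boxes of diameter at most $r$, disjoint from $\frac12B_*$ and $\frac12B_\circ$.
\end{itemize}
The parameters are chosen in the following order. First $K$ is large. Then $L$ is so large that $K\lambda^{-L}$ is very small. Next $R\ll\eps_0/K$ is so small that $B_\circ$ and the sets $f^jB_*$, $0\le j\le L$, are at mutual distances much greater than $KR$. The transverse radius of $B_*$ is then taken so small that $f^{-1}B_*\subset\frac14B_\circ$. Since $K$ is large, $f^{-1}B_*$ occupies less than half of the $\fm$-measure of each plaque of $\frac12B_\circ$. Finally $r$ is very small.

Let $I$ index the boxes. Let $S$ be the disjoint union of their transverse discs $T_i$, so that a state is a plaque of a box. For each box choose a function $w_i=b_i(u)\psi_i(s)$, positive exactly in its interior, with $b_i$ and $\psi_i$ Lipschitz and vanishing on the boundaries of their discs. Put
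\[
W=\sum_iw_i,\qquad\chi_i=w_i/W.
\]
For $s\in T_i$, let $\fm_s$ be the probability measure on $D_s$ proportional to $(b_i/W)\fm$. It is proportional to $\chi_i\fm$ whenever $\psi_i(s)>0$.

The letter $i$ is admissible at $s$ if $fD_s$ meets $B_i$. In that case it meets exactly one plaque of $B_i$, which we call $si$. Set $p_i(s)=\fm_s(\chi_i\circ f)$. These data have the required closedness and H\"older properties.

Along an infinite path, $fD_{s_j}$ meets $D_{s_{j+1}}$. So the sets $f^{-j}D_{s_j}$ converge to a point $x=x(s,a)$. This point depends continuously on the path and satisfies
\begin{equation}\label{eq:shadow}
d^u(x,D_{s_0})\le\sum_{j\ge1}\lambda^{-j}\diam^uD_{s_j}\le CKR.
\end{equation}

The chain can be generated as follows. Given $s_n$, sample $z_n$ from $\fm_{s_n}$, choose the letter $i$ with probability $\chi_i(fz_n)$, and move to $s_ni$. Let $\pi$ be the measure whose restriction to $T_i$ is the projection of $\chi_i\mu$. Then $\int\fm_s\,d\pi=\mu$, and $\pi$ is stationary. If $s_0$ has law $\pi$, each $f^{-n}z_n$ has law $\mu$, and these points converge to $x$. Thus $\mu=\int\sigma_s\,d\pi$.

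\begin{lemma}\label{lem:density}
The measures $\sigma_s$ have uniformly H\"older densities with respect to leaf volume, supported within distance $CKR$ of $D_s$.
\end{lemma}

\begin{proof}
Normalize $\fm$ on the local leaf of $s$, and let $\rho_n$ be the density of the law of $z_n$ with respect to $f^n_*\fm$. Then
\[
\rho_{n+1}=Q(\rho_n\circ f^{-1}),\qquad Q\rho(z)=\sum_i\chi_i(z)\,\fm_{s_i(z)}(\rho),
\]
where $s_i(z)$ is the plaque of $B_i$ through $z$. The operator $Q$ is Markov. So $\rho_n(z)$ is the expectation of $\rho_0$ at the end of a backward chain from $z$, which alternates a $Q$-step with $f^{-1}$.

At every $z$ some $\chi_i(z)$ is at least $1/\#I$. Hence there are $c,\delta>0$ such that $Q(z,\cdot)$ dominates $c$ times leaf volume on the $\delta$-ball about $z$. Two backward chains started within leaf distance $1$ remain within that distance. With probability bounded below, both make only very short $Q$-steps for a bounded time, after which they are $\delta/2$-close and can be coupled to the same point. Therefore $\rho_n$ oscillates by at most $Ce^{-cn}$ on leafwise sets of diameter $1$.

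It follows that the densities $\rho_n\circ f^n$ of $f^{-n}z_n$ converge uniformly at an exponential rate. Their limit is bounded and oscillates by at most $Ce^{-cn}$ on sets of diameter $\|Df\|^{-n}$. So it is H\"older. The support is given by \eqref{eq:shadow}.
\end{proof}

\subsection{Verification of the axioms}

\emph{Axiom (P1).} We may assume $d(s,s')\le C^{-1}\Lambda_n^{-C}$, since otherwise the inequality is trivial. Apply Lemma \ref{lem:hol} to the local leaves of $s$ and $s'$. Let $x$ be the $f^n$-preimage of the center of $D_{sa}$, and put $x'=Hx$.

By induction on $j\le n$, the point $f^jx'$ lies on the local leaf of $s'a_1\dots a_j$, within $CKR$ of the plaque. Indeed, the preceding step puts it on that local leaf. It is also close to $f^jx$, which is within $CKR$ of the box $B_{a_j}$. Thus $s'a$ is the transverse coordinate of $f^nx'$. This gives the distance estimate, and shows that $s'a$ is determined by $s$, $s'$, $n$ and $sa$. By symmetry we get the equivalence in (P1).

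\emph{Axiom (P2).} This is Margulis' thickening argument. Write $\sigma_s=\rho\vol_D$ on a local leaf $D$, and regard $\rho$ as a function of $u$. Put $r_n=e^{-cn}$. For a local leaf $D'$ within $r_n$ of $D$, the image of $H$ covers the support of $\rho$ in $D'$, because $H$ moves points by $O(r_n)$. Lemmas \ref{lem:hol} and \ref{lem:density} give
\[
\int_{D'}\rho\cdot\Psi\circ f^n\,d\vol=\sigma_s(\Psi\circ f^n)+O(r_n^\theta\|\Psi\|_{\text{H\"ol}}).
\]
Average over $D'$ with a bump function of the transverse coordinate. The left side becomes $\mu(\hat\rho\cdot\Psi\circ f^n)$, where $\hat\rho$ has H\"older norm $O(r_n^{-C})$ and $\mu(\hat\rho)=1+O(r_n^\theta)$. For small $c$, \eqref{eq:EM} now gives (P2).

\emph{Axiom (P3).} Choose $j$ such that $j^{-1}\log J_j$ is close to $h$ in $L^1(\mu)$. Cutting time into blocks of length $j$ and using (P2), we see that $n^{-1}\log J_n\to h$ in $\sigma_s$-probability, uniformly in $s$. Declare $s'$ typical if $|\log J_n-nh|\le\eps n/2$ somewhere on $f^{-n}\gamma_{s'}$.

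Bounded distortion and Lemma \ref{lem:density} give the required bound on $\sigma_s(f^{-n}\gamma_{s'})$. For typical $s'$, the sets $f^{-n}D_{s'}$ have volume at least $ce^{-(h+\eps/2)n}$. They lie in one local leaf and overlap at most $\#I$ times. This bounds their number.

\emph{Axiom (P4).} Suppose that $x=x(s,a)\in\frac14B_*$. By \eqref{eq:shadow}, $s_0\notin T_\circ$, and $s_1,\dots,s_L$ belong to small boxes. So the sum in \eqref{eq:shadow} is less than $R/100$. Hence $D_s$ meets $\frac12B_*$, and $s$ is the plaque of $B_*$ through $x$.

Let $R_2$ be the transverse radius of $B_*$. Put
\[
O=\{|u|<R/100,\ |s|<R_2/4\},\qquad S_*=\{s\in T_*:|s|<R_2/8\}.
\]
Let $q$ be the transverse coordinate, and let $\beta$ be H\"older and positive exactly on $O$. Let $F$ be the set of first letters of paths whose point is in $O$. Then (a) holds.

On $O$, the decompositions $\mu=\int\sigma_s\,d\pi=\int\fm_s\,d\pi$ are disintegrations along the same plaques. So $\sigma_s(\beta)=\fm_s(\beta)$ for almost every $s\in S_*$, and by continuity for every $s\in S_*$. This function is H\"older and bounded below.

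If $i\in F$, then $B_i$ is small and $f^{-1}B_i$ comes within leaf distance $R/100$ of $O$. Hence $f^{-1}B_i\subset\{|u|<R/10\}$. So on $S_*$ we have $p_F(s)\le\fm_s\{|u|<R/10\}\le1-c_0$. The letter $*$ is admissible only at states of $T_\circ$, where $p_*\le1/2$. This proves (b) and (c).

For $s\in T_*$, the set $\gamma_s$ lies in the local leaf of $s$, and local leaves are $\mu$-null. The conditional densities of $\mu$ are bounded above and below, and $\chi_*=1$ on $\frac12B_*$. These facts give (d), and Proposition \ref{prop:model} is proved.\qed

\section{Coupling schemes}\label{sec:schemes}
From now on we work with an arbitrary plaque model of entropy $h$.

\subsection{The target}
We use independent i.i.d.\ sequences $y^0,y^1,\dots$, indexed by $\Z$ and called \emph{streams}. Stream $0$ takes the values $1$ and $0$ with probabilities $p$ and $1-p$. Here $0<p<c_0$, and $p$ is so small that the entropy $h_0$ of this stream is less than $h$.

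Let $h_k$ be the total entropy of the streams $0,\dots,k$. Stream $k+1$ has entropy $(h-h_k)/2$ and a finite alphabet containing $0$ and $1$, with all symbols of positive probability. Let $(Y,T,\nu)$ be the product of all the streams, with the product topology and the shift $T$.

We shall prove that $X$ is finitarily isomorphic to $Y$. This proves Theorem \ref{thm:abstract}, since one value of $p$ serves for any two models. We write $\nu(v)$ for the probability of a finite word $v$.

\subsection{Schemes}
\begin{definition}
A \emph{scheme} of order $k$ and range $N$ assigns a weight $\kappa_s(a|y)\ge0$ to each $s\in S$, $y\in Y$ and word $a$ with $1\le|a|\le N$. The weight is H\"older in $s$ and vanishes unless $a$ is admissible at $s$. It depends on $y$ only through the streams $0,\dots,k$ at times in $(-N,|a|]$. Moreover,
\begin{align}
\sum_a\kappa_s(a|y)&=1,\label{eq:S1}\\
\sum_a\E\big[\kappa_s(a|y)\,\big|\,y_{\le0}\big]\,f_*^{-|a|}\sigma_{sa}&=\sigma_s.\label{eq:S2}
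\end{align}
\end{definition}

Given $y$, we build a random path from time $t$ and state $s$ by successive \emph{moves}. If a move begins at time $u$ in state $s_u$, its word $a$ is chosen with probability $\kappa_{s_u}(a|T^uy)$. Write $\PP^y_{t,s}$ and $\E^y_{t,s}$ for the resulting law and expectation.

A \emph{run} is an infinite sequence of moves of positive weight. The times at which moves begin are its \emph{joints}. Let $\tau(n)\in[n,n+N)$ be the first joint at or after time $n$. Let $x_u$ be the point of the path from time $u$ on, so that $x_{u+1}=fx_u$.

The moves completed by time $u$ do not involve $y_{>u}$. Suppose that $y_{\le t}$ is fixed and the later symbols are random. Iterating \eqref{eq:S2} and using \eqref{eq:nest}, we obtain:
\begin{equation}\label{eq:law}
\parbox{0.82\textwidth}{given that $u$ is a joint, the moves before $u$ and $y_{\le u}$, the symbols $y_{>u}$ have their original law, and $x_u$ has law $\sigma_{s_u}$.}
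\end{equation}
The old scheme stopped at a bounded stopping time of its sequence of moves again satisfies \eqref{eq:S1} and \eqref{eq:S2}.

\begin{lemma}\label{lem:minor}
If $E\subset S$ has diameter $r$, then for all $y$ and $t$,
\[
\sum\ \inf_{s\in E}\PP^y_{t,s}(\text{a given sequence of moves})\ge1-C\Lambda_n^Cr^\theta,
\]
where the sum is over sequences of moves ending at $\tau(t+n)$.
\end{lemma}

\begin{proof}
By (P1), a common initial word takes $E$ to a set of diameter at most $C\Lambda_n^Cr^\theta$. The infima over that set of the boundedly many weights of the next move sum to at least $1-C\Lambda_n^Cr^{\theta'}$. There are at most $n$ moves.
\end{proof}

Let $Z(\kappa)\subset X\times Y$ be the set of all limits of pairs $(x_t,T^ty)$ as $t\to\infty$, where $y$ and the run, started at time $0$, may vary with $t$. This set is compact and invariant. For random $y$, the marginals of $(x_t,T^ty)$ are $f^t_*\sigma_s$ and $\nu$. By (P2), $Z(\kappa)$ carries a coupling of $\mu$ and $\nu$.

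A scheme $\kappa'$ \emph{refines} $\kappa$ if each of its moves of positive weight is a concatenation of such moves of $\kappa$. Then $Z(\kappa')\subset Z(\kappa)$.

\subsection{Good schemes}
Call $y$ \emph{quiet} at time $t$ if replacing $y_{\le t}$ by zeros changes no weight $\kappa_s(a|T^uy)$ with $u\ge t$, whatever the symbols after $t$ are. This property depends only on $y_{(t-N,t]}$.

\begin{definition}
A scheme is \emph{good} if there is a nonempty open set $\Sigma\subset S_*$ for which the following hold.

\smallskip\noindent\textbf{(G1)} In a run started at time $0$, suppose that $t\ge N$ and $s_t\in\Sigma$. Then $t$ is a joint, $y^0_t=0$, and $y$ is quiet at $t$. Also, if $s\in\Sigma$ and $y_{\le0}=0$, then the move is a single letter, with $\kappa_s(i|y)=p_i(s)$.

\smallskip
Call a path \emph{cautious} if $a_{t+1}\notin F$ whenever $t\ge N$ and $s_t\in\Sigma$. Two sequences are \emph{linked at $s$} if they have runs from $(0,s)$ with the same cautious path and, from some time on, the same joints.

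\smallskip\noindent\textbf{(G2)} Let $s\in S$, and let $y,y'$ differ only at finitely many positive times. There is a finite chain from $y$ to $y'$ whose consecutive terms are linked at $s$. Each term differs from $y$ only at finitely many positive times.
\end{definition}

By (G1) and (P4b), any finite sequence of moves that is cautious so far extends to a cautious run.

\begin{lemma}\label{lem:start}
There is a good scheme of order $0$.
\end{lemma}

\begin{proof}
Take $N=1$ and
\[
\kappa_s(*|y)=\frac{p_*(s)}{1-p}\,\mathbf 1_{\{y^0_1=0\}},\qquad
\kappa_s(i|y)=p_i(s)\,\frac{1-\kappa_s(*|y)}{1-p_*(s)}\quad(i\ne*).
\]
The averages of these weights are the $p_i(s)$, and $\kappa_s(*|y)<1$ because $p<c_0$. Property (G1) holds with $\Sigma=S_*$ by (P4b) and (P4c). A path that uses only letters $i\ne*$ of positive probability is cautious, and is a run for every $y$. This gives (G2).
\end{proof}

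\begin{lemma}\label{lem:intensity}
Let $\kappa$ be good, and let $\phi$ be H\"older on $S$ and zero outside $\Sigma$. Start at $(0,s)$ with any fixed $y_{\le0}$ and random later symbols. Then for $t\ge N$,
\[
\E\phi(s_t)=\pi(\phi)+O(e^{-ct}\|\phi\|_{\text{H\"ol}}).
\]
\end{lemma}

\begin{proof}
Put $\Psi(x)=\beta(x)\phi(q(x))/\sigma_{q(x)}(\beta)$, extended by zero. This function is H\"older, and $\sigma_{s'}(\Psi)=\phi(s')$ for all $s'$ by (P4a). In particular $\mu(\Psi)=\pi(\phi)$. Both $\Psi(x_t)$ and $\phi(s_t)$ vanish unless $s_t\in\Sigma$, in which case $t$ is a joint. By \eqref{eq:law},
\[
\E\phi(s_t)=\E\Psi(x_t)=\sigma_s(\Psi\circ f^t).
\]
Apply (P2).
\end{proof}

\subsection{The main reduction}

\begin{proposition}\label{prop:XY}
There is $c_1>0$, depending only on the model, with the following property. For every good scheme of order $k$ and every $j$, there are a good refinement $\kappa'$ of order $k$ and an open set $U\subset X$ with $\mu(U)\ge c_1$. For $x\in U$, all $y$ with $(x,y)\in Z(\kappa')$ agree in the streams $0,\dots,k$ at the times $-j,\dots,j$.
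\end{proposition}

\begin{proposition}\label{prop:YX}
For every good scheme of order $k$ and every $\eps_1>0$, there are a good refinement $\kappa'$ of order $k+1$ and an open set $V\subset Y$ with $\nu(V)\ge1/100$. For $y\in V$, the set $\{x:(x,y)\in Z(\kappa')\}$ has diameter at most $\eps_1$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:abstract}]
Start with Lemma \ref{lem:start} and apply the two propositions alternately, with $j\to\infty$ and $\eps_1\to0$. The intersection $Z$ of the resulting sets is compact and invariant. By weak compactness it carries a coupling of $\mu$ and $\nu$.

Let $X_0$ be the set of $x$ whose fiber in $Z$ has at most one point. This set is Borel and invariant. It contains every point that belongs to infinitely many of the sets $U$, so $\mu(X_0)\ge c_1$. By ergodicity $\mu(X_0)=1$. Likewise, the corresponding set $Y_0$ has full measure.

Thus $Z\cap(X_0\times Y_0)$ carries the coupling. It is the graph of an equivariant measure preserving bijection $\Phi$ between invariant Borel sets of full measure. If $x_j\to x$ in the domain of $\Phi$, every accumulation point of $\Phi(x_j)$ lies in the fiber of $x$, and so equals $\Phi(x)$. Hence $\Phi$ is continuous. The same argument applies to $\Phi^{-1}$.
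\end{proof}

Theorem \ref{thm:main} follows from Theorem \ref{thm:abstract}, Proposition \ref{prop:model} and \S\ref{ss:bern}. For Corollary \ref{cor:open}, choose open sets $U_i$ whose traces on the domain of the isomorphism are the preimages of the cylinders $\{y_0=i\}$. Their pairwise intersections are open and null, hence empty.

\section{Loss of memory given the symbols}\label{sec:forget}
Fix a good scheme. In this section $y$ denotes only the finitely many streams that it uses, so the alphabet is finite.

\begin{proposition}\label{prop:forget}
For every $A>0$ and all large $n$ the following holds. Let $\phi\colon[n,n+N)\times S\to[0,1]$ have Lipschitz constant at most $\Lambda_n^A$ in the second variable. Put
\[
g(t,s;y)=\E^y_{t,s}\,\phi(\tau(n),s_{\tau(n)}).
\]
Outside a set of $y$ of measure at most $\Lambda_n^{-A}$, the oscillation of $g(t,s;y)$ over all $0\le t<N$ and $s\in S$ is at most $\Lambda_n^{-A}$.
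\end{proposition}

The function $g(t,s;y)$ depends only on $y_{>t-N}$. For fixed $y$, its values at successive joints form a martingale up to $\tau(n)$. By Lemma \ref{lem:minor} and (P1), it is H\"older in $s$ with a fixed exponent and a moderate norm, uniformly in $t$ and $y$.

Fix $\gamma<\gamma'<1/2$ and put $m=\lfloor n^{\gamma'}\rfloor$. Any moderate factor is then $e^{o(m)}$.

\subsection{Averaging over a window}
\begin{lemma}\label{lem:window}
Let $J=(u,u+m]\subset(0,n]$, and let $0\le t,t'\le u$. Uniformly in $s$, $s'$ and the symbols outside $J$,
\[
\big|\E_J\big(g(t,s;y)-g(t',s';y)\big)\big|\le e^{-cm}.
\]
\end{lemma}

\begin{proof}
Fix a Lipschitz function $\psi\colon S\to[0,1]$ supported in $\Sigma$ with $\pi(\psi)>0$. Given the path, mark each time $v\in J'=(u+m/2,u+m]$ independently with probability $\psi(s_v)$. By (G1), marked times are joints at which $y$ is quiet. So the marks depend only on moves completed by time $u+m$. In computing their law, we may therefore treat all the symbols after $u$ as random.

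By Lemma \ref{lem:intensity}, there is $L_0$ such that from any joint, the time $L_0$ steps later is marked with probability at least $c$, provided it lies in $J'$. Hence the probability that there is no mark is at most $e^{-cm}$.

Decompose according to the last marked time. This gives
\[
\E_Jg(t,s;y)=\sum_{v\in J'}\E_J\E^y_{t,s}\big[\psi(s_v)\Phi_v(s_v)\big]+O(e^{-cm}),
\]
where
\[
\Phi_v(s'')=\E_{(v,u+m]}\,\E^{y^\circ}_{v,s''}\Big[\phi(\tau(n),s_{\tau(n)})\prod_{v<v'\le u+m}(1-\psi(s_{v'}))\Big]
\]
and $y^\circ$ is $y$ with $y_{\le v}$ replaced by zeros. The function $\Phi_v$ depends only on the fixed symbols after $u+m$, and not on $(t,s)$. Its H\"older norm is moderate by Lemma \ref{lem:minor} and (P1).

Condition on the moves and symbols up to $\tau(u)$ and apply Lemma \ref{lem:intensity}. The term with index $v$ equals $\pi(\psi\Phi_v)+O(e^{-cm})$. The main terms are the same for $(t,s)$ and $(t',s')$.
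\end{proof}

\subsection{The influence of one symbol}
First we make (G2) uniform.

\begin{lemma}\label{lem:chain}
There are $L,c>0$ such that the following holds whenever $s\in S$ and $y,y'$ differ only at one time in $[1,N]$. There is a chain from $y$ to $y'$ whose terms agree with $y$ outside $[1,L]$. For each consecutive pair there are $u\le L$ and $s'\in S$ such that the two terms agree after time $u-N$, and for each of them
\[
\PP_{0,s}(u\text{ is a joint and }s_u=s')\ge c.
\]
\end{lemma}

\begin{proof}
For a given triple $(s,y,y')$, truncate the runs provided by (G2) at late common joints. The resulting finitely many weights depend on finitely many symbols, and they stay bounded below near $s$. So the same modifications of $y$ and the same words work for all nearby triples. The space of triples is compact.
\end{proof}

For a time $u$, define
\[
V(u)=\sup\ \E\big(g(t,s;y)-g(t',s';y)\big)^2,
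\]
where the supremum is over $t,t'\in[u,u+N)$ and $s,s'\in S$.

\begin{lemma}\label{lem:influence}
Let $u'\le n$, and let $J$ be an interval contained in $[t+N,u'-L]$. For $g=g(t,s;\cdot)$,
\[
\sum_{v\in J}\E(g-\E_{\{v\}}g)^2\le CV(u'),
\]
where $C$ depends only on the scheme.
\end{lemma}

\begin{proof}
For a joint $w$ and a state $s'$, put
\[
D(w,s',y)=\E^y_{w,s'}\big(g(\tau(w+L),s_{\tau(w+L)};y)-g(w,s';y)\big)^2.
\]
If the run reaches a joint $w''\le w+L$ in the state $s''$ with probability at least $c$, the martingale property gives
\[
\big(g(w'',s'';y)-g(w,s';y)\big)^2\le D(w,s',y)/c.
\]

Let $y,y'$ differ only at $v\in J$, and let $w=\tau(v-N)\in[v-N,v)$. The law of the moves up to $w$ is the same for $y$ and $y'$. Apply Lemma \ref{lem:chain} at $(w,s_w)$. Two consecutive terms of the chain give the same value of $g$ at their common joint and state. Removing repetitions, we may assume that the chain has bounded length. Hence
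\[
\big(g(w,s_w;y)-g(w,s_w;y')\big)^2\le C\max_{\tilde y}D(w,s_w,\tilde y),
\]
where $\tilde y$ ranges over the sequences that agree with $y$ outside $(w,w+L]$.

The maximum is at most a constant times the average over the symbols in that window. These symbols are independent of the moves up to $w$. By Jensen's inequality we obtain
\[
\E(g-\E_{\{v\}}g)^2\le C\,\E\,\E^y_{t,s}D(w,s_w,y).
\]
The right side is the expected sum of the squared martingale increments over certain moves beginning in $[v-N,v+L)$. Summing over $v$ counts each increment a bounded number of times. So the sum in the lemma is at most $C$ times the expected variance, given $y$, of $g(\tau(u'),s_{\tau(u')};y)$.

For any fixed state $\bar s$, that variance is at most
\[
\E^y_{t,s}\big(g(\tau(u'),s_{\tau(u')};y)-g(u',\bar s;y)\big)^2.
\]
The law of $(\tau(u'),s_{\tau(u')})$ depends only on $y_{\le u'+N}$. The two values of $g$, at given arguments, depend only on $y_{>u'-N}$. Conditioning on the $2N$ common symbols multiplies probabilities by a bounded factor. The expectation is therefore at most $CV(u')$.
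\end{proof}

\subsection{Proof of Proposition \ref{prop:forget}}
Let $G=g(t,s;\cdot)-g(t',s';\cdot)$ with $t,t'\in[u,u+N)$. Take $R$ consecutive windows of length $m$ beginning at $u+2N$, where $R$ is a large constant. For each window $J$, \eqref{eq:ES} and Lemma \ref{lem:window} give
\[
\E G^2\le\sum_{v\in J}\E(G-\E_{\{v\}}G)^2+e^{-cm}.
\]
Add these $R$ inequalities and apply Lemma \ref{lem:influence} to both terms of $G$, with $u'=u+(R+1)m$. If $R$ is large, we obtain
\[
V(u)\le\tfrac12V\big(u+(R+1)m\big)+e^{-cm}.
\]
Since $m^2=o(n)$ and $V\le1$, we can iterate this $m$ times. Thus $V(0)\le e^{-cm}$, with a smaller $c$.

Because $S$ has finite box dimension and $g$ has a moderate H\"older norm, there is a net of moderate cardinality that determines $g$ to within $\Lambda_n^{-A}/4$, for every $y$. Apply Chebyshev's inequality to all pairs of points of the net and all $0\le t,t'<N$. This proves the proposition.\qed

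\section{The orbit determines the symbols}\label{sec:XY}
We prove Proposition \ref{prop:XY}. Let $\kappa$ be the given scheme, with its $N$ and $\Sigma$. Words in $y$ refer to the streams $0,\dots,k$.

\subsection{Parameters}
By Lemma \ref{lem:sep}, fix $m\ge N$ and an open $m$-separated set $\Theta_1\subset\Sigma$ with $\pi(\Theta_1)\ge c_0/(32m)$. By \eqref{eq:OE}, there is a continuous $\phi\colon X\to[0,1]$ with compact support in $O(\Theta_1)$ and $\mu(\phi)\ge c_0^2/(64m)$.

We have $\sigma_s(\beta\cdot\phi\circ f^l)\to\sigma_s(\beta)\mu(\phi)$ uniformly in $s$ as $l\to\infty$. To see this, use \eqref{eq:nest} to split $\sigma_s$ into pieces on which $\beta$ is nearly constant, and apply (P2). Put $c_2=c_0^3/200$. For large $n$ and all $s\in S_*$,
\begin{equation}\label{eq:hit}
\sum_{l=n}^{n+m-1}\sigma_s(\beta\cdot\phi\circ f^l)\ge2c_2.
\end{equation}
Fix $\eps>0$ with $3\eps<h-h_k$ and $m\eps<c_2/2$. Take $n$ large, and let $\Theta\subset\Sigma$ be open and $2n$-separated, with $\pi(\Theta)\ge c_0/(64n)$.

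\subsection{A long move}
Fix $\bar s\in\Theta$. Let $\cE$ be the set of words $a$ admissible at $\bar s$ with $n\le|a|<n+m$ and $\bar sa\in\Theta_1$. Since $\Theta_1$ is $m$-separated, no word of $\cE$ is a proper prefix of another. Group these words into \emph{classes} $\rho$ by their length $|\rho|$ and their end state $\bar s\rho$.

Run $\kappa$ from $(0,s)$, with $s$ near $\bar s$, with $y_{\le0}=0$ and with random later symbols. For $a\in\cE$, let $L_s(a,v)$ be the probability that the path begins with $a$ and that $y_{[1,|a|]}=v$. On this event $|a|$ is a joint, by (G1). So $L_s(a,v)/\nu(v)$ is the probability of $a$ given any $y$ beginning with $v$. It is H\"older in $s$. Write $L_s(\rho)$ for the sum over a class, and use the same notation for other matrices.

Call $v$ typical if $\nu(v)\ge e^{-(h_k+\eps)|v|}$. Put
\[
\sA(a,v)=(1-c_0/2)\,L_{\bar s}(a,v)\,\mathbf 1_{\{v\text{ typical}\}},
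\]
and let $\sA'$ be given by Lemma \ref{lem:prune}. Call a class $\rho$ \emph{forced} if $\sA(\rho)>(1-c_0)L_{\bar s}(\rho)$ and $\sA'$ has exactly one nonzero entry $(a_\rho,v_\rho)$ in $\rho$.

For large $n$, uniformly in $\bar s$, the unforced classes have total $L_{\bar s}$-mass less than $c_2$. Indeed, the atypical columns have total mass $o(1)$. By Markov's inequality, so do the classes that fail the first condition. At most $me^{(h_k+\eps)(n+m)}$ classes have more than one entry in $\sA'$. By \eqref{eq:law} and (P3), each class with a typical end state has mass at most $e^{-(h-\eps)n}$, and the other classes have total mass at most $m\eps$.

By closedness of admissibility, continuity and (P1), there are a neighborhood $W\subset\Theta$ of $\bar s$ and open sets $W_\rho\subset\Theta_1$ with the following properties for $s\in W$.
\begin{enumerate}
\item[(i)] If $a$ is admissible at $s$ and $|a|=|\rho|$, then $sa\in W_\rho$ if and only if $a\in\rho$. In that case $sa$ depends only on $s$ and $\rho$.
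\item[(ii)] If $n\le|a|<n+m$ and $sa\in q(\supp\phi)$, then $a\in\cE$.
\item[(iii)] $L_s>\sA$ at every nonzero entry of $\sA$. For forced classes, $\sA(\rho)>(1-c_0)L_s(\rho)$. The unforced classes have total $L_s$-mass less than $c_2$.
\end{enumerate}

For $s\in W$ we define a \emph{long move}. Paths that do not begin with a word of $\cE$ keep their probabilities under $\kappa$ and are stopped at $\tau(n+m)$. For $a\in\rho\subset\cE$ and a letter $i$, the word $ai$ receives the weight
\begin{equation}\label{eq:coin}
\frac{(L_s-\sA)(a,v)\,p'_i+\sA'(a,v)\,p''_i}{\nu(v)},\qquad v=y_{[1,|a|]}.
\end{equation}
For an unforced class we take $p'_i=p''_i=p_i(sa)$. For a forced class we put $\vartheta=\sA(\rho)/L_s(\rho)$ and
\[
p'_i=\frac{p_i(sa)}{1-p_F(sa)}\,\mathbf 1_{\{i\notin F\}},\qquad p''_i=\frac{p_i(sa)-(1-\vartheta)p'_i}{\vartheta}.
\]
Both are probability vectors, because $\vartheta>1-c_0\ge p_F(sa)$.

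Compare this with $\kappa$ stopped one letter after a word of $\cE$. By (G1), that letter has law $p_i(sa)$ under $\kappa$, independently of $y$. Since $\sA$ and $\sA'$ have the same column sums, \eqref{eq:S1} is preserved. They also have the same class sums, and $(1-\vartheta)p'+\vartheta p''=p(sa)$. So each pair $(\rho,i)$ keeps its total probability, and \eqref{eq:S2} is preserved.

The weights are H\"older in $s$, and the move has length at most $2n$. Each word of positive weight is a concatenation of old moves of positive weight. Two further properties follow from \eqref{eq:coin} and (iii):
\begin{enumerate}
\item[(iv)] If $a$ lies in a forced class $\rho$, $i\in F$, and $ai$ has positive weight, then $y_{[1,|a|]}=v_\rho$.
\item[(v)] If $a\in\cE$, $i\notin F$, and $ai$ has positive probability under $\kappa$ given $y$, then it has positive weight in the long move.
\end{enumerate}

\subsection{The new scheme}
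Choose finitely many disjoint compact sets in $\Theta$, each inside one neighborhood $W$ as above, of total measure at least $\pi(\Theta)/2$. For each of them choose a Lipschitz function $\chi\colon S\to[0,1]$, supported in that $W$ and equal to $1$ on an open neighborhood $W'$ of the compact set. We take the supports to be disjoint and to miss a nonempty open set $\Sigma'\subset\Theta$.

The scheme $\kappa'$ is as follows. If $y$ is quiet for $\kappa$ at the current time, make the corresponding long move with probability $\chi(s)$. In all other cases make an old move. This is a refinement of order $k$ and range $N'=2n$.

Since $\Theta$ is $2n$-separated, no visit to $\Theta$ occurs strictly inside a long move. Hence every visit to $\Theta$ at a time $t\ge N'$ is a new joint. A sequence that is quiet for $\kappa$ is also quiet for $\kappa'$, because zeroing its past changes neither the later old weights nor the later quiet times. This proves (G1) with $\Sigma'$.

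For (G2), take two old runs that link a pair of sequences. In each run, group the old moves into long moves whenever the long move has positive probability of being chosen. The path is cautious, so (v) shows that the resulting weights are positive. By separation, whether a time is a new joint is determined by the path, the old joints and the symbols within a bounded distance of that time. So the new joints eventually agree, and the two sequences are linked for $\kappa'$.

\subsection{Reading the symbols}
For each $W'$ and each of its forced classes $\rho$, consider the open set
\[
U_\rho=O(W')\cap f^{-|\rho|}O(W_\rho).
\]
Suppose that a run of $\kappa'$ has $x_t\in U_\rho$ with $t\ge N'$. By (P4a) we have $s_t\in W'$, so a long move begins at $t$. By (P4a) and (i), its word lies in $\rho$ and is followed by a letter of $F$. By (iv), $y_{(t,t+|\rho|]}=v_\rho$. Since $U_\rho$ is open, it follows that
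\[
(x,y)\in Z(\kappa'),\ x\in U_\rho\quad\Longrightarrow\quad y_{[1,|\rho|]}=v_\rho.
\]

Let $U_0$ be the union of all these sets, and let $s\in W'$. On $\gamma_s$, the events $f^{-l}O(\Theta_1)$ with $n\le l<n+m$ are disjoint. By \eqref{eq:hit}, (i) and (ii), the union of the sets $O\cap f^{-|\rho|}O(W_\rho)$ over all classes has $\sigma_s$-measure at least $2c_2$. By \eqref{eq:law}, a class contributes at most $L_s(\rho)$. So (iii) gives $\sigma_s(U_0)\ge c_2$, and
\[
\mu(U_0)\ge c_2\pi(\Theta)/2\ge c_0c_2/(128n).
\]
The first $n$ iterates of $U_0\subset O(\Theta)$ are disjoint modulo null sets, by separation. Hence $U=\bigcup_{j<t<n-j}f^tU_0$ has measure at least $c_1=c_0c_2/256$ when $n$ is large. This proves Proposition \ref{prop:XY}.\qed

\section{The symbols determine the orbit}\label{sec:YX}
We prove Proposition \ref{prop:YX}. Let $\kappa$ be the given scheme, with its $N$ and $\Sigma$. Write $y$ for the streams $0,\dots,k$ and $\zeta$ for stream $k+1$. The entropy of $\zeta$ is $\delta=(h-h_k)/2$. Fix $\eps>0$ with $4\eps<\delta$ and $N\eps<1/20$.

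\subsection{Anchors}
Let $\ell$ be much larger than $N$ and than the number $\ell_0$ that Lemma \ref{lem:dense} gives for $\Sigma$. Call a time $t$ a \emph{signal} if
\[
y^0_{t-\ell}=0,\qquad y^0_u=1\ \text{ for }t-\ell<u\le t,\qquad\zeta_t=1.
\]
Let $\varrho$ be the probability of this event, and put $n=\lfloor1/(10\varrho)\rfloor$. Thus $n$ grows exponentially with $\ell$.

A signal $t$ is an \emph{anchor} if there is no signal in $[t-5n,t)$. Signals at distance at most $\ell$ exclude each other, and signals at greater distance are independent. So a given time is an anchor with probability at least $\varrho/2$.

A move of the new scheme $\kappa'$ begins with an old move, say from time $u$ to time $u'$. If $(u,u']$ contains no anchor, the move ends there. Otherwise it continues with a \emph{long part}, which we now define. Shift time so that the anchor is at $0$. The long part then starts at some $(t,s)$ with $0\le t<N$.

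\subsection{Common minorants}
Choose a Lipschitz partition of unity $(\eta_c)$ on $S$ whose supports $S_c$ have diameter at most $\Lambda_n^{-A}$, where $A$ is a large constant. The number of these \emph{cells} and the Lipschitz constants can be taken moderate.

For the old scheme and a given $y$, let $\sG_{t,s}(a)$ be the probability that the word from time $t$ to $\tau(3n)$ is $a$. For $\tau\in[3n,3n+N)$, put
\[
\sP_{t,s}(\tau,c)=\sum_{|a|=\tau-t}\sG_{t,s}(a)\,\eta_c(sa),\qquad
\uP(\tau,c)=\inf_{0\le t<N,\ s\in S}\sP_{t,s}(\tau,c).
\]
These quantities depend only on $y_{(-N,\tau]}$. For each $(t,s)$, the numbers $\sP_{t,s}(\tau,c)$ sum to $1$. Apply Proposition \ref{prop:forget}, with a larger exponent, to each of the moderately many pairs $(\tau,c)$. Conditioning on $y_{(-N,0]}$ costs only a bounded factor. So, uniformly in the past,
\begin{equation}\label{eq:minorP}
\E\Big[\sum_{\tau,c}\uP(\tau,c)\,\Big|\,y_{\le0}\Big]\longrightarrow1\qquad(n\to\infty).
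\end{equation}

Next, let $\sK_{\tau,s'}(b)$ be the probability that the old scheme, started at $(\tau,s')$, produces the word $b$ up to $\tau(4n)$. Fix $(\tau,c)$. By Lemma \ref{lem:minor}, for large $A$ the numbers $\inf_{s'\in S_c}\sK_{\tau,s'}(b)$ sum to $1-o(1)$.

Group the words with positive infimum into classes, by their length and their end state from one chosen point of $S_c$. By (P1), words in one class have the same end state from every point of $S_c$. Define
\[
\sK^\flat_{\tau,c}(b)=\inf_{s'\in S_c}\sK_{\tau,s'}(b)
\]
if the end state of the class is typical in the sense of (P3) and the word $v=y_{(\tau,\tau+|b|]}$ satisfies $|\log\nu(v)+h_k|v||\le\eps|v|$. Otherwise put $\sK^\flat_{\tau,c}(b)=0$. There are at most $N$ possible lengths. So \eqref{eq:law}, (P3) and the law of large numbers give, for large $n$,
\begin{equation}\label{eq:minorK}
\E\Big[\sum_b\sK^\flat_{\tau,c}(b)\,\Big|\,y_{\le\tau}\Big]\ge1-2N\eps.
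\end{equation}

For each value of $y_{(\tau-N,\tau]}$, apply Lemma \ref{lem:prune} to the matrix $\nu(v)\sK^\flat_{\tau,c}(b)$. Its rows are the words $b$ and its columns are the words $v$, with nonzero entries only when $|b|=|v|$. Write the resulting matrix as $\nu(v)\sK^\sharp_{\tau,c}(b)$.

For each $y$, the sums of $\sK^\sharp$ and $\sK^\flat$ over words of a given length agree. Their sums over a class have the same expectation given $y_{\le\tau}$. The new matrix has at most $Ce^{(h+\eps)n}$ nonzero entries, and its nonzero columns satisfy $\nu(v)\le Ce^{-(h_k-\eps)n}$. Therefore
\begin{equation}\label{eq:count}
\E\big[\#\{b:\sK^\sharp_{\tau,c}(b)>0\}\,\big|\,y_{\le\tau}\big]\le Ce^{(2\delta+2\eps)n}.
\end{equation}

\subsection{The long part}
There are two kinds of outcomes. A \emph{main} outcome is a triple $(\tau,c,b)$, with mass
\[
\uP(\tau,c)\,\sK^\sharp_{\tau,c}(b).
\]
This mass does not depend on $(t,s)$. A \emph{residual} outcome is a triple $(a,c,b)$, with mass
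\[
\sG_{t,s}(a)\,\eta_c(sa)\Big(\sK_{\tau,sa}(b)-\frac{\uP(\tau,c)}{\sP_{t,s}(\tau,c)}\,\sK^\flat_{\tau,c}(b)\Big),\qquad\tau=t+|a|.
\]
The ratio is understood to be zero when $\uP(\tau,c)=0$. All masses are nonnegative, and they add up to $1$.

We select an outcome by the interval method of simulation \cite{HH}. Represent the outcomes by subintervals of $[0,1]$ whose lengths are their masses. Lay out the main intervals from the left and the residual intervals from the right. On each side, order them by increasing end time $\tau+|b|$, with a fixed rule for ties. The position of an interval then depends on $y$ only up to its end time. The positions of the main intervals do not depend on $(t,s)$.

Also divide $[0,1]$ into intervals $J_\omega$ of length $\nu(\omega)$, indexed by the values of $\omega=\zeta_{(N,3n]}$. Given $\omega$, choose a uniform point in $J_\omega$.
\begin{itemize}
\item If it falls in the residual interval $(a,c,b)$, the long part is $ab$.
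\item If it falls in the main interval $(\tau,c,b)$, choose a word $a$ of length $\tau-t$ with probability $\sG_{t,s}(a)\eta_c(sa)/\sP_{t,s}(\tau,c)$. The long part is again $ab$.
\end{itemize}

The resulting weights are H\"older in $s$, since every denominator is bounded below by a positive number $\uP(\tau,c)$. They sum to $1$ and involve no symbols beyond the end of the word. After averaging over $\omega$, the triple $(a,c,b)$ has probability
\[
\sG_{t,s}(a)\,\eta_c(sa)\Big(\sK_{\tau,sa}(b)+\frac{\uP(\tau,c)}{\sP_{t,s}(\tau,c)}\big(\sK^\sharp_{\tau,c}(b)-\sK^\flat_{\tau,c}(b)\big)\Big).
\]
Given $y_{\le\tau}$, the correction has mean zero on every class. So \eqref{eq:S2} follows from the same identity for the stopped old scheme.

If $\sK^\sharp_{\tau,c}(b)>0$, then $\sK_{\tau,s'}(b)>0$ for all $s'\in S_c$. Thus $\kappa'$ is a refinement of $\kappa$, of order $k+1$ and range $N'=6n$. Anchors are more than $5n$ apart, so in a run started at time $0$ every positive anchor gives rise to a long part.

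\subsection{The new scheme is good}
Take $\Sigma'\subset\Sigma$ from Lemma \ref{lem:dense}, for paths of length $6n$. Suppose that $s_t\in\Sigma'$ with $t\ge N'$. By (G1) for $\kappa$, the time $t$ is an old joint at which $y$ is quiet. Moreover $y^0$ vanishes at the times $t,t-\ell_0,t-2\ell_0,\dots$ back to $t-5n-\ell$.

So there is no signal in $[t-5n,t]$. Hence $t$ is not inside a long part, and it is a new joint. Zeroing the past up to $t$ changes neither the later signals nor the later anchors. A later anchor is at least $\ell>N$ steps after $t$, so its long part is also unchanged. Thus the sequence is quiet at $t$ for $\kappa'$. After a zero past, time $1$ is not a signal, so the move from $\Sigma'$ is the old one. This proves (G1).

For (G2), let $(y,\zeta)$ and $(y',\zeta')$ differ at finitely many positive times. Take an old chain $y=y^{(0)},\dots,y^{(r)}=y'$. Choose $t_0$ after which all these sequences agree, $\zeta$ and $\zeta'$ agree, and the linking runs have common joints. Choose $t_1>t_0+20n$ such that, for $(y,\zeta)$,
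\begin{center}
either $t_1+1$ is an anchor, or there is no anchor after $t_1-5n$.
\end{center}
The same then holds for $(y',\zeta')$. Let $\zeta^\circ$ be $\zeta$ with the symbols in $[1,t_1]$ replaced by zeros. The sequence $\zeta'$ gives the same $\zeta^\circ$.

The sequences $(y^{(i)},\zeta^\circ)$ have no anchors in $[1,t_1]$. To link two consecutive ones, follow the old linking runs up to a common joint in $(t_1-N,t_1]$. Then continue with a single cautious run of $\kappa'$.

It remains to link $(y,\zeta)$ to $(y,\zeta^\circ)$; the primed pair is handled in the same way. Follow a cautious run for $(y,\zeta)$ up to its last joint $u\le t_1$. By the choice of $t_1$, we have $u>t_1-N$. When split into old moves, this is also the beginning of a run for $(y,\zeta^\circ)$. Continue it by a cautious run for $(y,\zeta^\circ)$.

If $t_1+1$ is an anchor, the two sequences have the same anchors after $t_1$ and the same long parts there. So the continuation serves for both. In the other case $(y,\zeta)$ has no further anchors, and the continuation, split into old moves, is a run for it. The joints agree after the last anchor of $(y,\zeta^\circ)$ has been passed, and that anchor is at most $t_1+5n$. This proves (G2).

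\subsection{Reading the orbit}
Condition on the past, with an anchor at time $0$. By \eqref{eq:minorP} and \eqref{eq:minorK}, the expected total length of the main intervals is at least $3/4$ for large $n$. By \eqref{eq:count}, their expected number is at most $e^{(2\delta+2\eps)n+o(n)}$.

The word $\omega$ is independent of $y$. With probability $1-o(1)$, it satisfies $\nu(\omega)\le e^{-(3\delta-\eps)n}$. Since $4\eps<\delta$, the interval $J_\omega$ contains an endpoint of a main interval with probability $o(1)$. So with conditional probability at least $1/2$, it is contained in a single main interval $(\tau,c,b)$.

Let $V_0\subset Y$ be the event that $0$ is an anchor and this containment holds. It depends on finitely many symbols, and $\nu(V_0)\ge\varrho/4$. On $V_0$, the symbols determine $(\tau,c,b)$. Every run started before the anchor is in $S_c$ at time $\tau$ and then follows the word $b$.

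By uniform continuity of the point, there is $j$ such that two paths have points at distance at most $\eps_1$ if their initial states are close enough and their first $j$ letters agree. By (P1) and the choice of $A$, two of our runs with the same $(\tau,c,b)$ have states at distance $o(1)$ throughout $[\tau,4n]$. Their points $x_u$ are therefore within $\eps_1$ of each other for $3n+N\le u\le4n-j$. This property passes to the limits that define $Z(\kappa')$.

Put $V=\bigcup_{u=3n+N}^{4n-j}T^uV_0$. The union is disjoint because anchors are more than $5n$ apart. For large $n$,
\[
\nu(V)\ge\frac n2\cdot\frac\varrho4\ge\frac1{100}.
\]
This proves Proposition \ref{prop:YX}, and completes the proof of Theorem \ref{thm:main}.\qed

\section{Examples}\label{sec:ex}

\emph{Anosov flows.} Let $f$ be the time-$t$ map, $t\ne0$, of a volume preserving Anosov flow. Then \eqref{eq:slow} holds with $Df^n|E^{cs}$ bounded. Exponential mixing is known for smooth contact Anosov flows \cite{Dol,Liv}, which gives Corollary \ref{cor:geo}. It is also known for topologically mixing $C^\infty$ Anosov flows in dimension three \cite{TZ}. Theorem \ref{thm:main} applies to all these maps.

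\emph{Skew products.} Let $A$ be a smooth volume preserving Anosov diffeomorphism of a connected manifold. Let $g_t$ be the geodesic flow of a closed hyperbolic surface, and let $\varphi$ be a smooth positive function. The map
\[
f(x,z)=(Ax,g_{\varphi(x)}z)
\]
is exponentially mixing by \cite[Theorem 4.1(a)]{DDKN}. Its derivative preserves the generator of $g_t$. On the quotient by that line, the derivative is block triangular with uniformly hyperbolic diagonal blocks, and so is uniformly hyperbolic. Hence $f$ has a slow center and is finitarily Bernoulli.

\emph{Algebraic maps and products.} Consider an ergodic automorphism of a torus or a nilmanifold, or an exponentially mixing translation of positive entropy on a compact quotient of a Lie group by a lattice. Such a map has polynomial growth on $E^{cs}$. For exponential mixing in these cases see \cite{Lind,GS,KM}. Both hypotheses of Theorem \ref{thm:main} are preserved by direct products. So the theorem also applies to products of any of the maps in this section, and any two such products of equal entropy are finitarily isomorphic.

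\end{document}
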